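\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Mgn}{\mathcal{M}_{g,n}}
\newcommand{\barMgn}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\Tgn}{\mathcal{T}_{g,n}}
\newcommand{\ol}{\overline}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ddbar}{\ii\partial\ol{\partial}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\GL}{\mathrm{GL}_2^+(\RR)}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
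\DeclareMathOperator{\Char}{CC}

\title[The Euler characteristic bounds the volume]
{The Euler characteristic bounds the Weil--Petersson volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth closed subvariety of the moduli space of pointed
curves has non-zero orbifold Euler characteristic, of sign $(-1)^{\dim}$. This
determines the sign for all components of strata of $k$-differentials and for
all $\GL$-orbit closures. It follows from an explicit lower bound in terms of the
Weil--Petersson volume, which holds for all perverse sheaves and extends the
canonical class inequality to bases of any dimension.
\par
We then prove the corresponding form of the Singer conjecture: in a
sufficiently deep tower of finite covers of such a subvariety, the middle Betti
number is the only one that grows linearly with the degree.
\end{abstract}

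\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

A projectivized stratum of $k$-differentials is the locus in $\Mgn$ where the
marked points, taken with prescribed multiplicities, form a $k$-canonical
divisor. Strata and the $\GL$-orbit closures they contain are the phase spaces of
Teichm\"uller dynamics, and little is known about their topology, see the
survey~\cite{CY26}. The first invariant to consider is the orbifold Euler
characteristic~$\chi$. It is expressed as a sum over level graphs
in~\cite{CMZ22} for strata and in~\cite{CMS23} for linear subvarieties. These
sums do not reveal the sign of~$\chi$, although the values tabulated
in~\cite{CMZ22} for holomorphic strata alternate with the dimension. For strata there is now
a closed formula~\cite{CGMSS26}, which shows for example that $\chi<0$ for the
minimal abelian strata. No such formula is available for general linear subvarieties.
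\par
The Hopf and Singer conjectures predict that a closed aspherical manifold of
real dimension~$2d$ satisfies $(-1)^d\chi \geq 0$ and that its $L^2$-Betti numbers
vanish outside degree~$d$. Both conclusions hold for $\Mgn$ (\cite{HZ86},
\cite{McM00}). Do they hold for strata and orbit closures, which are not compact
and in general not aspherical~\cite{CHQY26}? We answer this question, with strict
inequality, for all smooth closed subvarieties of~$\Mgn$.
\par
\medskip
\paragraph{\bf The inequality}
We work over~$\CC$ and put $N = 2g-2+n>0$. Let $\kappa_1$ be the
Arbarello--Cornalba class on $\barMgn$, which is ample~\cite{Cor93}. If $B$ is
irreducible of dimension~$d$ and $f\colon B \to \Mgn$ is quasi-finite, we write
$\kappa_1^d[B]$ for the integral of~$\kappa_1^d$ over the closure of $f(B)$
in~$\barMgn$, multiplied by the degree of~$f$ onto its image. This positive number is
$d!/(2\pi^2)^d$ times the Weil--Petersson volume of~$B$. Degrees and Euler
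characteristics are always taken in the orbifold sense.
\par
\begin{Thm} \label{thm:main}
Let $B$ be a smooth connected Deligne--Mumford stack of dimension $d\geq 1$ and
let $f\colon B \to \Mgn$ be quasi-finite and affine. Then
\begin{equation} \label{eq:main}
(-1)^d \chi(B) \;>\; \frac{d+1}{(2N)^d}\; \kappa_1^d[B] \;>\; 0\,.
\end{equation}
\end{Thm}
\par
The hypothesis holds if $f$ is finite, and also if $B$ is an affine variety and
$f$ is quasi-finite. It cannot be weakened to quasi-finiteness, since removing
points from a surface lowers~$\chi$. If $B$ is a curve of genus~$b$ with $s$
punctures, then~\eqref{eq:main} reads $\deg\kappa_1 < N(2b-2+s)$. This is the
canonical class inequality of Vojta~\cite{Voj88}, in the strict form due to
Tan~\cite{Tan95} and Liu~\cite{Liu96}. We do not claim that our constant is optimal.
For $B = \mathcal{M}_g$, however, both sides of the first inequality have size
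$g^{2g}e^{O(g)}$ by \cite{HZ86}, \cite{Gru01} and~\cite{ST01}.
\par
Theorem~\ref{thm:main} is a special case of a statement about sheaves. A
constructible complex~$F$ has a characteristic cycle
$\Char(F) = \sum_Z m_Z \Lambda_Z$, where $\Lambda_Z$ is the conormal variety of the
closed irreducible subvariety~$Z$, see Section~\ref{sec:CC}. We write
$d_Z = \dim Z$.
\par
\begin{Thm} \label{thm:perverse}
Every perverse sheaf $F$ on $\Mgn$ satisfies
\[
\chi(\Mgn,F) \;\geq\; \sum_Z m_Z\, \frac{d_Z+1}{(2N)^{d_Z}}\; \kappa_1^{d_Z}[Z]\,,
\]
with strict inequality unless $F$ has finite support. In particular
$\chi(\Mgn,F)>0$ if $F \neq 0$.
\end{Thm}
\par
Non-negativity of Euler characteristics of perverse sheaves is known on
semi-abelian varieties~\cite{FK00}, hence for $g=0$, and on projective manifolds
with nef cotangent bundle, with strict positivity in the ample case
(\cite{LMW21}, \cite{AW25}). The result closest to ours is due to Akdenizli and
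Memariansorkhabi~\cite{AM26}, who prove positivity and explicit lower bounds on
ball quotients, including non-compact ones. On $\Mgn$ the logarithmic
cotangent bundle is in general not ample, and the Weil--Petersson metric is
incomplete with unbounded curvature.
\par
\medskip
\paragraph{\bf Strata and orbit closures}
A \emph{linear subvariety} of a stratum of holomorphic or meromorphic
$k$-differentials is a closed irreducible algebraic subvariety~$\cN$ that is
locally a finite union of linear subspaces in period coordinates. Examples are
the components of the stratum, the components of loci defined by linear residue
conditions, and the $\GL$-orbit closures of holomorphic one-forms
(\cite{EM18}, \cite{EMM15}, \cite{Fil16}). We denote by $\PP\cN$ the
\emph{normalization} of $\cN/\CC^*$.
\par
\begin{Cor} \label{cor:linear}
\begin{itemize}
\item[i)] For every linear subvariety $\cN$ the Euler characteristic
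$\chi(\PP\cN)$ is non-zero and has sign $(-1)^{\dim \PP\cN}$.
\item[ii)] For every $E>0$, a stratum of holomorphic abelian differentials
contains only finitely many orbit closures~$\cN$ with $|\chi(\PP\cN)| \leq E$.
\end{itemize}
\end{Cor}
\par
For closed orbits, part~ii) is the finiteness of Teichm\"uller curves of bounded
area, see~\cite{SW10}.
\par
\medskip
\paragraph{\bf Betti numbers}
Suppose that $f\colon B \to \Mgn$ is finite. A tower
$\dots \to B_2 \to B_1 \to B$ of connected finite \'etale Galois covers of~$B$ is
\emph{deep} if $B_1$ is a manifold and $\bigcap_j \pi_1(B_j)$ maps trivially to the
mapping class group. Deep towers exist, since the mapping class group is
residually finite and virtually torsion free.
\par
\begin{Thm} \label{thm:singer}
Let $B$ be smooth and connected of dimension $d \geq 1$, and finite over~$\Mgn$. For
every deep tower,
\[
\lim_{j \to \infty} \frac{b_k(B_j)}{\deg(B_j/B)} \;=\;
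\begin{cases} |\chi(B)| > 0 & \text{if $k=d$,} \\ 0 & \text{if $k \neq d$.}
\end{cases}
\]
\end{Thm}
\par
By L\"uck's approximation theorem~\cite{Luc94} these limits are the $L^2$-Betti
numbers of the cover of~$B$ defined by $\bigcap_j \pi_1(B_j)$. The theorem thus
computes the $L^2$-Betti numbers of the lifts of strata and orbit closures to
Teichm\"uller space. It gives those of the universal cover whenever $\pi_1(B)$ is
residually finite. We make no claim about the universal cover otherwise.
\par
\medskip
\paragraph{\bf The metric}
For a closed irreducible subvariety $Z \subset \Mgn$, let $\epsilon_Z$ be the top
Chern form of the cotangent bundle of the smooth locus~$Z_{\reg}$, taken with
respect to the induced Weil--Petersson metric. If $Z$ is a point, then
$\epsilon_Z=1$. Theorems~\ref{thm:main} and~\ref{thm:perverse} rest on the
following Gauss--Bonnet formula.
\par
\begin{Thm} \label{thm:GB}
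The form $\epsilon_Z$ is absolutely integrable for every~$Z$, and every algebraically
constructible complex~$F$ satisfies
\[
\chi(\Mgn,F) \;=\; \sum_Z m_Z \int_{Z_{\reg}} \epsilon_Z\,.
\]
\end{Thm}
\par
For the constant sheaf on $\mathcal{M}_g$ this goes back to Liu, Sun and
Yau~\cite{LSY08}, who show that the Weil--Petersson metric is good in the sense of
Mumford~\cite{Mum77}. Goodness does not pass to subbundles, and we have no control
over the second fundamental form of~$Z$ near the boundary. Chern--Weil formulas
that do not require goodness are known for subquotients of Hodge
bundles~\cite[Theorem~5.20]{Kol87} and for the flat area on strata~\cite{CMZ24}.
As in those papers, we show directly that the error term in Stokes' theorem tends
to zero. We do this in Section~\ref{sec:CW}, using only the sign of the curvature
and a bound on the metric itself. In Section~\ref{sec:Euler} we bound
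$\epsilon_Z$ pointwise from below by the corresponding form of a complex
hyperbolic space. Section~\ref{sec:Singer} contains the proof of
Theorem~\ref{thm:singer}.

\section{Weil--Petersson geometry and characteristic cycles}
\label{sec:background}

This section fixes normalizations and states the known results that we use. A general
reference for the Weil--Petersson metric, including the case of punctured
surfaces, is~\cite{Wol10}.

\subsection{The curvature tensor}
\label{sec:curv}

A point of $\Mgn$ is a complete hyperbolic surface~$X$ with $n$ cusps, with area
form $dA$ of total mass $2\pi N$. The tangent space at~$X$ consists of the harmonic
Beltrami differentials $\mu = \ol{q}/ds^2$, where $q$ is an integrable holomorphic
quadratic differential. The function $|\mu|$ is bounded and tends to zero at the
cusps. If $\mu_i$ represents $\partial/\partial t_i$, the Weil--Petersson metric
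$h_{WP}$ and its K\"ahler form are
\[
g_{i\bar j} = \int_X f_{i \bar j}\, dA\,, \qquad
\omega = \ii \sum g_{i \bar j}\, dt_i \wedge d\ol{t}_j\,, \qquad
\text{where } f_{i\bar j} = \mu_i \ol{\mu_j}\,.
\]
For any K\"ahler metric we put
$R_{i\bar j k \bar l} = \partial_k \ol{\partial}_l\, g_{i \bar j}$ at the center of
normal coordinates. Negative curvature thus corresponds to positive
$R_{i \bar i k \bar k}$.
\par
Let $\Delta \leq 0$ be the Laplacian of~$X$ and let $G = 2(2-\Delta)^{-1}$. This is a
bounded, self-adjoint, positive definite operator on $L^2(X)$ with $G1=1$, and its
integral kernel $G(x,y)$ is symmetric and positive. The formula of
Tromba~\cite{Tro86} and Wolpert~\cite{Wol86} states that $R = R'+R''$ with
\begin{equation} \label{eq:TW}
R'_{i\bar j k \bar l} = \int_X G(f_{i\bar j})\, f_{k \bar l}\, dA\,, \qquad
R''_{i\bar j k \bar l} = \int_X G(f_{i\bar l})\, f_{k \bar j}\, dA\,.
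\end{equation}
In particular $h_{WP}$ is Griffiths semi-negative. Recall that a hermitian metric
is Griffiths semi-negative if and only if $|v|^2$ is plurisubharmonic for each
local holomorphic section~$v$. This property passes to pullbacks, to subbundles
and to sums of metrics.

\subsection{The boundary}
\label{sec:boundary}

We fix a finite \'etale Galois cover $M \to \Mgn$ by a variety, together with a
smooth projective compactification~$\ol{M}$ such that $D = \ol{M} \smallsetminus M$
has simple normal crossings and $\ol{M} \to \barMgn$ is logarithmically \'etale. Such a
space is obtained from the smooth covers in~\cite{BP00} by blowing up boundary
strata. Thus $T_{\ol{M}}(-\log D)$ is the pullback of the logarithmic tangent bundle
of~$\barMgn$. Orbifold Euler characteristics, degrees and integrals on $\Mgn$ are
those on~$M$ divided by $\deg(M/\Mgn)$. We may therefore prove
Theorems~\ref{thm:perverse} and~\ref{thm:GB} on~$M$.
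\par
Let $s_D$ be the canonical section of $\mathcal{O}(D)$ and choose a smooth norm
such that $\rho = -\log \|s_D\|^2 \geq 1$. We use three facts.
\begin{itemize}
\item[(W1)] In plumbing coordinates $h_{WP}$ is comparable to
$\sum |dt_i/t_i|^2\,\bigl|\log|t_i|\bigr|^{-3} + \sum |ds_j|^2$, where the $t_i$ open the
nodes (\cite{Mas76}, \cite{Wol10}). Hence for any smooth metric~$h_1$ on
$T_{\ol{M}}(-\log D)$ there is a constant~$C$ with
\[ C^{-1} \rho^{-3}\, h_1 \;\leq\; h_{WP} \;\leq\; C\, h_1 \quad \text{on } M\,. \]
\item[(W2)] The line bundle $\kappa_1$ has a continuous metric on $\ol{M}$ that is
smooth on~$M$ and has Chern form $\omega/2\pi^2$ there (\cite{Wol86}, \cite{Wol90};
for $n>0$ see \cite{Wol07}, \cite{Fre09}).
\item[(W3)] On Teichm\"uller space $\Tgn$ the form $\omega$ has a primitive that is
bounded with respect to the Teichm\"uller metric~\cite{McM00}.
\end{itemize}

\subsection{The logarithmic index formula}
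\label{sec:CC}

For a closed irreducible subvariety $Z \subset M$ let $\Lambda_Z \subset T^*M$ be the
closure of the conormal bundle of~$Z_{\reg}$. The characteristic cycle
$\Char(F) = \sum m_Z \Lambda_Z$ of an algebraically constructible complex is a
finite sum. We normalize it so that $\Char(\CC_Z[d_Z]) = \Lambda_Z$ for smooth~$Z$. If
$F$ is perverse, then all $m_Z$ are non-negative. If moreover $Z$ is an irreducible
component of the support, then $m_Z>0$ is the rank of the local system $F[-d_Z]$ on a
dense open subset of~$Z$. See~\cite[Chapters~IX and~X]{KS90}.
\par
Let $\ol{\Lambda}_Z$ be the closure of $\Lambda_Z$ in the total space of
$\Omega^1_{\ol{M}}(\log D)$. The logarithmic index formula of Wu and Zhou
(\cite{WZ21}, see also~\cite{MRWW24}) is
\begin{equation} \label{eq:index}
\chi(M,F) \;=\; \sum_Z m_Z\, \bigl(\ol{\Lambda}_Z \cdot \ol{M}\bigr)\,,
\end{equation}
where the parentheses denote the intersection number with the zero section.

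\section{The induced metric computes Chern numbers}
\label{sec:CW}

The goal of this section is Theorem~\ref{thm:GB}. We begin in a general setting. Let $Y$ be a
projective manifold of dimension $d \geq 1$, let $D_Y$ be an effective divisor, possibly
zero, and let $U$ be the complement of its support. As before we put
$\rho = -\log\|s_{D_Y}\|^2 \geq 1$. The following bound is standard in
pluripotential theory.
\par
\begin{Lemma} \label{le:mass}
Let $\theta$ be a K\"ahler form on~$Y$. Let $u_1,\dots,u_d$ be smooth functions
on~$U$, bounded above, with $\theta + \ddbar u_j \geq 0$. Then
\[ \int_U (\theta + \ddbar u_1) \wedge \dots \wedge (\theta + \ddbar u_d)
\;\leq\; \int_Y \theta^d\,. \]
\end{Lemma}
\par
\begin{proof}
Being bounded above, each $u_j$ extends to a $\theta$-plurisubharmonic function
on~$Y$. The functions $\max(u_j,-k)$ are bounded and $\theta$-plurisubharmonic, so
their Bedford--Taylor product~\cite{BT82} is a positive measure of mass
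$\int_Y \theta^d$. It agrees with the integrand on the open set
$\{y \in U: u_j(y) > -k \text{ for all } j\}$. These sets exhaust~$U$ as $k\to\infty$.
\end{proof}
\par
We write $\Theta(h)$ for the Chern curvature of a hermitian metric~$h$. For an
invariant polynomial~$\Phi$ we abbreviate $\Phi(h) = \Phi(\frac{\ii}{2\pi}\Theta(h))$.
\par
\begin{Prop} \label{prop:CW}
Let $S$ be a holomorphic vector bundle of rank~$r$ on~$Y$ with a smooth
metric~$h_1$. Let $h$ be a smooth Griffiths semi-negative metric on $S|_U$ such that
\[ C^{-1}\rho^{-p}\, h_1 \;\leq\; h \;\leq\; C\, h_1 \]
for some $C,p>0$. Then for every homogeneous invariant polynomial~$\Phi$ of
degree~$d$ the form $\Phi(h)$ is absolutely integrable, and
$\int_U \Phi(h) = \int_Y \Phi(h_1)$.
\end{Prop}
\par
\begin{proof}
After rescaling $h_1$ we may assume $h \leq h_1$. We put $h_s = (1-s)h + s h_1$ and
$\Theta_s = \Theta(h_s)$ for $0 \leq s \leq 1$. The constants $C_1,C_2,\dots$ below
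depend neither on~$s$ nor on the cutoff parameter~$T$.
\par
\medskip
\paragraph{\bf Step~1} We dominate $\Theta_s$ by a K\"ahler form of bounded mass. The
form $\beta = \ddbar \rho$ on~$U$ extends smoothly to~$Y$. Choose a K\"ahler
form~$\omega_Y$ on~$Y$ so large that $\pm\beta \leq \omega_Y$ and that
$\ii\Theta_1 \leq \omega_Y \otimes \mathrm{id}$ in the sense of Griffiths. If $\phi$ is a
local potential of~$\omega_Y$, then $e^\phi h$ and $e^\phi h_1$ are Griffiths
semi-negative, and hence so is $e^\phi h_s$. In other words
\[ W_s \;=\; \omega_Y \otimes \mathrm{id} - \ii\Theta_s \]
is Griffiths semi-positive. Thus $\Omega_s = \omega_Y + \tr W_s$ is a K\"ahler form
on~$U$ with $\Omega_s \geq \omega_Y$. The form $\theta = \Omega_1$ is K\"ahler on all
of~$Y$, and
\begin{equation} \label{eq:Omegas}
\Omega_s \;=\; \theta + \ddbar u_s\,, \qquad
u_s = \log \frac{\det h_s}{\det h_1} \;\leq\; 0\,.
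\end{equation}
For a tangent vector~$v$ of $\Omega_s$-length one, the endomorphism $W_s(v,\ol{v})$
is semi-positive of trace at most one, and $0 \leq \omega_Y(v,\ol{v}) \leq 1$. Hence
$\Theta_s(v,\ol{v})$ has operator norm at most one with respect to~$h_s$. By polarization,
\begin{equation} \label{eq:curvbound}
|\Theta_s|_{\Omega_s,h_s} \;\leq\; C_1 \quad \text{on } U\,.
\end{equation}
In particular $|\Phi(h)| \leq C_2\, \Omega_0^d$, which is integrable
by~\eqref{eq:Omegas} and Lemma~\ref{le:mass}.
\par
\medskip
\paragraph{\bf Step~2} We construct cutoff functions. Put $\psi = \rho^{1/2} \geq 1$. Then
\[ \ddbar \psi \;=\; \frac{\beta}{2\psi} -
\frac{\ii\,\partial\psi \wedge \ol{\partial}\psi}{\psi}\,, \qquad \text{so} \qquad
\Omega' \,:=\, \theta - \ddbar\psi \;\geq\; \frac{\theta}{2} +
\frac{\ii\,\partial\psi \wedge \ol{\partial}\psi}{\psi}\,. \]
Since $-\psi$ is bounded above, Lemma~\ref{le:mass} gives
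\begin{equation} \label{eq:mixedmass}
\int_U \Omega' \wedge \Omega_s^{d-1} \;\leq\; \int_Y \theta^d\,.
\end{equation}
Fix a smooth function $\varphi\colon \RR \to [0,1]$ equal to $1$ on $(-\infty,1]$ and
to~$0$ on $[2,\infty)$. For $T \geq 1$ the function $\varphi_T = \varphi(\psi/T)$ is
supported in the compact set $\{\psi \leq 2T\} \subset U$. We have
\[ \ddbar\varphi_T \;=\; \frac{\varphi'(\psi/T)}{T}\, \ddbar\psi
+ \frac{\varphi''(\psi/T)}{T^2}\, \ii\,\partial\psi\wedge\ol{\partial}\psi\,. \]
On the support $T^{-2} \leq 2/(T\psi)$, and therefore
\begin{equation} \label{eq:cutoff}
\pm\, \ddbar\varphi_T \;\leq\; \frac{C_3}{T}\, \Omega'\,.
\end{equation}
\par
\medskip
\paragraph{\bf Step~3} We apply Stokes' theorem. By the transgression formula of
Bott and Chern~\cite{BC65},
\[ \frac{d}{ds}\, \Phi(h_s) \;=\; \ddbar \gamma_s \quad \text{on } U\,, \]
where $\gamma_s$ is a constant multiple of the polarization of~$\Phi$ evaluated at
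$(L_s,\Theta_s,\dots,\Theta_s)$, with $L_s = h_s^{-1}(h_1-h)$. The endomorphism~$L_s$ is
self-adjoint for~$h_s$. Its eigenvalues are $(1-\lambda)/((1-s)\lambda+s)$, where
$\lambda$ runs over the eigenvalues of~$h$ with respect to~$h_1$. On the support
of~$\varphi_T$ we have $\lambda_T \leq \lambda \leq 1$ with
$\lambda_T = C_4^{-1}T^{-2p} \leq 1$. There \eqref{eq:curvbound} gives
\[ |\gamma_s|_{\Omega_s} \;\leq\; C_5\, \ell_T(s)\,, \qquad \text{where} \quad
\ell_T(s) = \frac{1-\lambda_T}{(1-s)\lambda_T+s}\,. \]
By~\eqref{eq:cutoff} the $\Omega_s$-norm of $\ddbar\varphi_T$ is at most $C_6/T$ times
the trace of~$\Omega'$ with respect to~$\Omega_s$. Using~\eqref{eq:mixedmass} and
$\int_0^1 \ell_T(s)\,ds = -\log \lambda_T$ we obtain
\begin{align*}
\Bigl| \int_U \varphi_T \bigl(\Phi(h_1) - \Phi(h)\bigr) \Bigr|
&\;=\; \Bigl| \int_0^1 \int_U \ddbar\varphi_T \wedge \gamma_s \; ds \Bigr| \\
&\;\leq\; \frac{C_7}{T} \int_0^1 \ell_T(s) \int_U \Omega' \wedge \Omega_s^{d-1}\; ds
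\;\leq\; C_8\, \frac{1+\log T}{T}\,.
\end{align*}
Now let $T \to \infty$ and use dominated convergence, which Step~1 justifies.
\end{proof}
\par
\begin{proof}[Proof of Theorem~\ref{thm:GB}]
By~\eqref{eq:index} it suffices to prove that $\epsilon_Z$ is integrable with
integral $(\ol{\Lambda}_Z \cdot \ol{M})$. This is clear if $Z$ is a point, so
let $d = d_Z \geq 1$.
\par
The tangent spaces of $Z_{\reg}$ lift it to the Grassmann bundle of $d$-planes in
$T_{\ol{M}}(-\log D)$. Let $Y$ be a projective resolution of the closure of this lift,
and let $\nu\colon Y \to \ol{M}$ be the projection. It maps $Y$ birationally onto the
closure of~$Z$. The tautological subbundle $S \subset \nu^* T_{\ol{M}}(-\log D)$ agrees
with the tangent bundle of~$Z$ over a dense open set. The total space of its
annihilator $S^\perp \subset \nu^*\Omega^1_{\ol{M}}(\log D)$ therefore maps properly and
birationally onto~$\ol{\Lambda}_Z$. The projection formula and the excess
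intersection formula give
\[ \bigl(\ol{\Lambda}_Z \cdot \ol{M}\bigr) \;=\;
\int_Y c_d\bigl(\nu^*\Omega^1_{\ol{M}}(\log D)/S^\perp\bigr)
\;=\; \int_Y c_d(S^\vee)\,. \]
Put $D_Y = \nu^*D$, so that $U = \nu^{-1}(M)$. The restriction~$h$ of $\nu^*h_{WP}$
to~$S|_U$ is a smooth Griffiths semi-negative metric. By~(W1) it satisfies the
bounds of Proposition~\ref{prop:CW} with $p=3$. The top Chern form of its dual
equals $\nu^*\epsilon_Z$ on a dense Zariski open set. The proposition now gives both
claims.
\end{proof}
\par
We can also apply Proposition~\ref{prop:CW} to the dual of the line
bundle~$\nu^*\kappa_1$, with the metric from~(W2). This recovers the familiar identity
\begin{equation} \label{eq:volume}
\int_{Z_{\reg}} \Bigl(\frac{\omega}{2\pi^2}\Bigr)^{d_Z} \;=\; \kappa_1^{d_Z}[Z]\,.
\end{equation}

\section{The Euler form dominates the volume form}
\label{sec:Euler}

We now prove Theorems~\ref{thm:main} and~\ref{thm:perverse}. We start by writing
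the top Chern form as a polynomial in the curvature. For tensors
$R^1,\dots,R^d$ with components $R^s_{i\bar j k \bar l}$, where $1 \leq i,j,k,l \leq d$, put
\begin{equation} \label{eq:defe}
e(R^1,\dots,R^d) \;=\; \frac{1}{(d!)^2} \sum_{\sigma,\tau,\xi,\zeta \in S_d}
\sgn(\sigma\tau\xi\zeta) \prod_{s=1}^d
R^s_{\sigma(s)\,\ol{\tau(s)}\,\xi(s)\,\ol{\zeta(s)}}\,.
\end{equation}
This is symmetric and multilinear, and we write $e(R) = e(R,\dots,R)$. If $R^Z$ is the
curvature tensor of $Z_{\reg}$ in an orthonormal basis and $d = d_Z$, then expanding the
determinant gives
\begin{equation} \label{eq:epse}
\epsilon_Z \;=\; \det\Bigl( \frac{\ii}{2\pi} \sum_{k,l} R^Z_{i \bar j k \bar l}\,
dt_k \wedge d\ol{t}_l \Bigr)_{i,j} \;=\; e(R^Z)\, \Bigl(\frac{\omega}{2\pi}\Bigr)^d\,.
\end{equation}
\par
A complex $d \times d$ matrix~$A$ defines three tensors, one for each way of
pairing the indices:
\[ A^{\I}_{i \bar j k \bar l} = A_{ik}\ol{A_{jl}}\,, \qquad
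A^{\II}_{i \bar j k \bar l} = A_{il}\ol{A_{jk}}\,, \qquad
A^{\III}_{i \bar j k \bar l} = A_{ij}\ol{A_{lk}}\,. \]
Let $\mathcal{C}^{\I}$ and $\mathcal{C}^{\II}$ be the closed convex cones generated by
the tensors of the first and the second kind. They correspond to Nakano and dual Nakano
semi-negativity, and part~i) of the next lemma is the classical sum of squares
argument for Chern forms, see~\cite{BC65}. We write $\one$ for the identity matrix.
\par
\begin{Lemma} \label{le:algebra}
\begin{itemize}
\item[i)] If $R^1$ and $R^2$ both lie in $\mathcal{C}^{\I}$, or both lie in
$\mathcal{C}^{\II}$, then $e(R^1+R^2) \geq e(R^1)$.
\item[ii)] For $0 \leq k \leq d$ and all matrices $A_1,\dots,A_k$,
\[ e(A_1^{\III},\dots,A_k^{\III},\one^{\II},\dots,\one^{\II}) \;\geq\; 0\,. \]
The inequality is strict if $k=1$ and $A_1 \neq 0$.
\item[iii)] We have $e(\one^{\III} + \one^{\II}) = d+1$.
\end{itemize}
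\end{Lemma}
\par
\begin{proof}
For tensors of the same kind $\I$ or $\II$ the sum~\eqref{eq:defe} factors:
\[ e(A_1^{\I},\dots,A_d^{\I}) \;=\; e(A_1^{\II},\dots,A_d^{\II}) \;=\;
\Bigl| \frac{1}{d!} \sum_{\sigma,\tau} \sgn(\sigma\tau)
\prod_{s} (A_s)_{\sigma(s)\tau(s)} \Bigr|^2\,. \]
So the multilinear form~$e$ is non-negative when all its arguments lie in one of
the two cones. Expanding $e(R^1+R^2)$ proves~i).
\par
For~ii) note that $\one^{\II}_{i\bar j k \bar l} = \delta_{il}\delta_{jk}$. The only
terms that contribute to~\eqref{eq:defe} are those with $\zeta(s) = \sigma(s)$ and
$\xi(s) = \tau(s)$ for all $s>k$. We group them according to the restrictions $u$
and~$v$ of $\sigma$ and~$\tau$ to $\{k+1,\dots,d\}$. The quantity in~ii) then equals
\begin{equation} \label{eq:tails}
\frac{1}{(d!)^2} \sum_{u,v}\; \Bigl| \sum_{\sigma \supset u,\; \tau \supset v}
\sgn(\sigma\tau) \prod_{s=1}^k (A_s)_{\sigma(s)\tau(s)} \Bigr|^2 \;\geq\; 0\,,
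\end{equation}
where the inner sum runs over the permutations extending $u$ and~$v$. For $k=1$
this is $d^{-2}\sum_{i,j}|(A_1)_{ij}|^2$.
\par
Suppose finally that $A_1 = \dots = A_k = \one$. The inner sum in~\eqref{eq:tails}
has absolute value~$k!$ if $u$ and~$v$ have the same image, and it vanishes
otherwise. There are $\binom{d}{k}((d-k)!)^2$ pairs with the same image, so
\eqref{eq:tails} equals $\binom{d}{k}^{-1}$. Each of the $d+1$ terms of the
binomial expansion of $e(\one^{\III} + \one^{\II})$ is thus equal to one.
\end{proof}
\par
The Weil--Petersson curvature lies in both cones, as is known, see~\cite{LSY08}. We use
the first cone to discard the second fundamental form and the second cone to
discard most of~$R''$.
\par
\begin{Prop} \label{prop:pointwise}
If $d = d_Z \geq 1$, then at every point of $Z_{\reg}$
\[ \epsilon_Z \;>\; \frac{d+1}{(2N)^d}\, \Bigl(\frac{\omega}{2\pi^2}\Bigr)^d\,. \]
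\end{Prop}
\par
\begin{proof}
Let $\mu_1,\dots,\mu_d$ be an orthonormal basis of the tangent space of~$Z$ at~$X$.
We restrict the tensors $R$, $R'$ and $R''$ of~\eqref{eq:TW} to this subspace and put
$a = 1/(2\pi N)$. By~\eqref{eq:epse} we have to show that $e(R^Z) > (d+1)a^d$.
\par
We first use that the kernel of~$G$ is positive. For $x,y \in X$ define matrices
\[ P(x,y)_{ik} = \mu_i(x)\mu_k(y) + \mu_k(x)\mu_i(y)\,, \qquad
Q(x,y)_{il} = \mu_i(x)\ol{\mu_l(y)}\,. \]
A change of local coordinates at $x$ and~$y$ multiplies them by scalars of absolute
value one, so $P^{\I}$ and $Q^{\II}$ are well-defined. Since $G(x,y)$ is symmetric,
\eqref{eq:TW} becomes
\[ R = \frac12 \iint G(x,y)\, P(x,y)^{\I}\, dA\, dA\,, \qquad
R' = \iint G(x,y)\, Q(x,y)^{\II}\, dA\, dA\,. \]
Hence $R \in \mathcal{C}^{\I}$ and $R' \in \mathcal{C}^{\II}$.
\par
Next we use that $G$ is positive as an operator. Write
$f_{i\bar j} = a\,\delta_{ij} + f^\circ_{i \bar j}$, so that $f^\circ_{i\bar j}$ has mean
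zero. The Gram matrix of the functions $G^{1/2}f^\circ_{i \bar j}$ is positive
semi-definite, so there are finitely many matrices~$A_\alpha$ with
\[ \bigl\langle G f^\circ_{i \bar j}\,,\, f^\circ_{l \bar k} \bigr\rangle_{L^2(X)}
\;=\; \sum_\alpha (A_\alpha)_{ij}\, \ol{(A_\alpha)_{lk}}\,. \]
As $G$ is self-adjoint and $G1=1$, the formulas~\eqref{eq:TW} now read
\begin{equation} \label{eq:split}
R' = a\,\one^{\III} + \sum_\alpha A_\alpha^{\III}\,, \qquad
R'' = a\,\one^{\II} + \sum_\alpha A_\alpha^{\II}\,.
\end{equation}
The function $|\mu_1|^2$ is not constant: it has zeros if $n=0$ and tends to zero
at the cusps if $n>0$. Thus $f^\circ_{1\bar 1} \neq 0$, and some $A_\alpha$ is non-zero.
\par
By the Gauss equation, $R^Z = R + \sum_m H_m^{\I}$, where the matrices~$H_m$ are the
components of the second fundamental form in an orthonormal basis of the normal
space. We apply Lemma~\ref{le:algebra}~i) first in $\mathcal{C}^{\I}$ and then
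in~$\mathcal{C}^{\II}$. With~\eqref{eq:split} this gives
\[ e(R^Z) \;\geq\; e(R) \;\geq\; e(R' + a\,\one^{\II}) \;=\;
e\Bigl(a\,\one^{\III} + a\,\one^{\II} + \sum_\alpha A_\alpha^{\III}\Bigr)\,. \]
Expand the last expression multilinearly. By part~ii) of the lemma all terms are
non-negative, and at least one term involving some~$A_\alpha$ is positive. By
part~iii) the terms involving no $A_\alpha$ add up to $(d+1)a^d$.
\end{proof}
\par
\begin{proof}[Proof of Theorem~\ref{thm:perverse}]
All $m_Z$ are non-negative. The inequality follows from Theorem~\ref{thm:GB},
Proposition~\ref{prop:pointwise} and~\eqref{eq:volume}. The remaining claims hold
because $m_Z>0$ for each component~$Z$ of the support and $\kappa_1$ is ample.
\end{proof}
\par
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $f$ is quasi-finite and affine, $F = Rf_*\CC_B[d]$ is perverse
by~\cite[Corollaire~4.1.3]{BBD82}. Its Euler characteristic is $(-1)^d\chi(B)$. Its
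support is the closure~$Z$ of $f(B)$, and $m_Z$ is the degree of $B \to Z$. Apply
Theorem~\ref{thm:perverse} and keep only the term of~$Z$.
\end{proof}
\par
\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Labeling the zeros and poles is a finite \'etale cover of the stratum. With labels,
the projectivized stratum is a closed substack of~$\Mgn$. Strata are smooth and have
period coordinates~\cite{BCGGM19}, and the local branches of~$\cN$ are linear. Hence
$\PP\cN$ is smooth and, after labeling, finite over~$\Mgn$. Part~i) follows from
Theorem~\ref{thm:main}, the case of dimension zero being trivial.
\par
For~ii) suppose that $\cN_1,\cN_2,\dots$ are distinct orbit closures with
$|\chi(\PP\cN_j)| \leq E$. We may assume that all $\PP\cN_j$ have the same
dimension~$d$. Let $Z_j$ be the closure, in the coarse space of $\barMgn$, of the
image of~$\cN_j$ with all its labelings. By Theorem~\ref{thm:main} the
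$\kappa_1$-degrees of the~$Z_j$ are bounded, since the orders of stabilizers
in~$\Mgn$ are bounded. Chow varieties are compact, so after passing to a subsequence
the~$Z_j$ converge in the Hausdorff topology to the support of a $d$-dimensional
algebraic cycle.
\par
On the other hand, by~\cite[Theorem~2.3]{EMM15} there is an orbit
closure~$\cN_\infty$ that contains a further subsequence of the~$\cN_j$ and in which
this subsequence equidistributes. Since the $\cN_j$ are distinct,
$\dim \PP\cN_\infty > d$. Every point in the image of $\PP\cN_\infty$ is a limit of points
of the~$Z_j$, a contradiction.
\end{proof}

\section{Only the middle Betti number grows}
\label{sec:Singer}

Let $B$ and the tower be as in Theorem~\ref{thm:singer}. We put
$q_j = \deg(B_j/B_1)$ and $\Gamma = \pi_1(B_1)/\bigcap_j \pi_1(B_j)$. The
monodromy representation factors through~$\Gamma$. Let $r_k(j)$ be the rank of
\[ \kappa_1 \cup \colon H^k(B_j,\QQ) \longrightarrow H^{k+2}(B_j,\QQ)\,. \]
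We follow Gromov's argument for compact K\"ahler hyperbolic manifolds~\cite{Gro91}, in
which the Lefschetz map is shown to be both injective and zero. We carry it out on finite
covers, where no control of a complete metric on~$B$ is needed. The two
halves of the argument are the following propositions.
\par
\begin{Prop} \label{prop:lefschetz}
We have $b_k(B_j) \leq r_k(j) + o(q_j)$ for $k<d$, and
$b_k(B_j) \leq r_{k-2}(j) + o(q_j)$ for $k>d$.
\end{Prop}
\par
\begin{Prop} \label{prop:bounded}
We have $r_k(j) = o(q_j)$ for all~$k$.
\end{Prop}
\par
Together they give $b_k(B_j) = o(q_j)$ for $k \neq d$. Since $\chi$ is multiplicative in
covers, $b_d(B_j)/\deg(B_j/B)$ tends to $(-1)^d\chi(B)$, which is positive by
Theorem~\ref{thm:main}. This proves Theorem~\ref{thm:singer}.
\par
\begin{proof}[Proof of Proposition~\ref{prop:lefschetz}]
Take the closure of the image of~$B_1$ in the coarse space of~$\barMgn$ and normalize
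it in the function field of~$B_1$. The result is a projective variety on which
$\kappa_1$ is ample. Since $f$ is finite, the preimage of the interior of the moduli space
is exactly~$B_1$. By blowing up centers in the boundary we obtain a smooth projective
compactification~$Y$ of~$B_1$ with simple normal crossing boundary~$\partial Y$. It
carries an ample class~$L$ that differs from a positive multiple of~$\kappa_1$ by a
divisor supported on~$\partial Y$.
\par
Let $Y_j$ be the normalization of~$Y$ in~$B_j$. It is finite over~$Y$ and has only
abelian quotient singularities. Hence $H^*(Y_j,\QQ)$ satisfies the hard Lefschetz
theorem for the pullback of~$L$. In particular $L \cup$ is injective on $H^k$ for
$k<d$ and surjective onto $H^k$ for $k>d$. It thus suffices to show that the
kernel and the cokernel of the restriction map
\begin{equation} \label{eq:restr}
H^*(Y_j,\QQ) \longrightarrow H^*(B_j,\QQ)
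\end{equation}
have dimension $o(q_j)$. There is nothing to prove if $\partial Y$ is empty.
\par
A small disc transverse to a component of $\partial Y$ parameterizes curves whose stable
limit is nodal. A power of its monodromy is a non-empty product of positive powers of
Dehn twists along disjoint essential curves. The loop around the component therefore has
infinite order in~$\Gamma$. Consequently the smallest ramification index~$e_j$ of
$Y_j \to Y$ over a boundary component tends to infinity. The cover is Galois, so every
point of $\partial Y$ has at most $q_j/e_j$ preimages. Fix a triangulation of~$Y$ in
which all closed boundary strata are subcomplexes. The map $Y_j \to Y$ is a topological
covering over each open stratum, so $\partial Y_j = Y_j \smallsetminus B_j$ is a union of
$O(q_j/e_j)$ open simplices.
\par
Let $\iota\colon B_j \to Y_j$ be the inclusion. Each point of~$Y_j$ has a basis of
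neighborhoods whose intersection with~$B_j$ is a connected finite cover of a
product of discs and punctured discs. Such a cover is homotopy equivalent to a torus of
dimension at most~$d$. Thus $\iota_*\QQ = \QQ$. For $p>0$ the sheaves $R^p\iota_*\QQ$
are supported on~$\partial Y_j$, are constant on its open simplices, and have total rank at
most~$2^d$. The hypercohomology of the cone of $\QQ \to R\iota_*\QQ$ therefore has
dimension $O(q_j/e_j) = o(q_j)$. This dimension is the sum of the dimensions of the
kernel and the cokernel of~\eqref{eq:restr}.
\end{proof}
\par
\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
Choose a finite simplicial complex~$\Sigma$ with ordered vertices and a piecewise smooth
homotopy equivalence $\Sigma \to B_1$. Let $\Sigma_j$ and $\widetilde{\Sigma}$ be the covers
corresponding to $B_j$ and to~$\Gamma$. Let $c$ be an integral simplicial cocycle
on~$\Sigma$ that represents a positive multiple of~$\kappa_1$. We denote its lifts by
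the same letter.
\par
There is an equivariant map $\widetilde{\Sigma} \to \Tgn$, under which the edges have
uniformly bounded Teichm\"uller length. By~(W2) a multiple of the cocycle obtained by
integrating~$\omega$ differs from~$c$ by the coboundary of a cochain on the finite
complex~$\Sigma$. Integrating the primitive from~(W3) over the edges, we find that
\[ c = \delta b \quad \text{on } \widetilde{\Sigma} \]
for some \emph{bounded} real $1$-cochain~$b$.
\par
On any of these covers let $C^k$ be the space of square-summable $k$-cochains and let
$\mathcal{Z}^k \subset C^k$ be the subspace of cocycles. Consider
\[ \Psi\colon C^k \oplus C^{k+1} \to C^{k+1} \oplus C^{k+2}\,, \qquad
\Psi(x,y) = (\delta x,\; c \cup x - \delta y)\,. \]
The projection $\ker\Psi \to \mathcal{Z}^k$ to the first factor has kernel
$\mathcal{Z}^{k+1}$. Its image consists of the cocycles~$x$ with
$c \cup x \in \delta C^{k+1}$. On the finite cover~$\Sigma_j$ this gives
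\begin{equation} \label{eq:rank}
r_k(j) \;=\; \dim \mathcal{Z}^k + \dim \mathcal{Z}^{k+1} - \dim \ker\Psi\,.
\end{equation}
On $\widetilde{\Sigma}$ the projection is surjective. Indeed, for $x \in \mathcal{Z}^k$ we
have $c \cup x = \delta(b \cup x)$, and $b \cup x$ is square-summable because $b$ is
bounded. By additivity of the von Neumann dimension, the right hand side
of~\eqref{eq:rank} vanishes on~$\widetilde{\Sigma}$ when $\dim$ is replaced
by~$\dim_\Gamma$.
\par
The maps $\delta$ and $\Psi$ are given by matrices over~$\ZZ\Gamma$. By L\"uck's
approximation theorem (\cite{Luc94}, \cite[Chapter~13]{Luc02}), the dimension of the
kernel of such a matrix on~$\Sigma_j$, divided by~$q_j$, converges to the von Neumann
dimension of its kernel on~$\widetilde{\Sigma}$. Applying this to the three terms
of~\eqref{eq:rank} gives $r_k(j)/q_j \to 0$.
\end{proof}

\end{document}
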